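\documentclass[oneside]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\PP}{\mathbb P}
\newcommand{\pH}[1]{{}^{p}\mathcal H^{#1}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}

\title{Kashiwara's conjecture over arbitrary traits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the arithmetic Kashiwara conjecture of Esnault and Kerz over every equicharacteristic trait. In a given family, we also prove it over mixed characteristic traits which have large residue characteristic or are sufficiently ramified. For sheaves of geometric origin, we show that the general mixed characteristic case is equivalent to Deligne's monodromy-weight conjecture. The latter already follows from the semisimplicity of graded nearby cycles on the cone $xy=zw$, and it suffices to prove it for stalks of geometrically irreducible local systems on open subsets of the line.
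\end{abstract}
\maketitle

\section*{Introduction}
Let $\cO$ be a strictly henselian discrete valuation ring with fraction field $K$. Let $f\colon X\to Y$ be a proper morphism of $\cO$-schemes and $M$ a geometrically semisimple arithmetic perverse sheaf on $X_K$. The arithmetic Kashiwara conjecture \cite[Conj.~9.7]{EK} makes two predictions about the unipotent nearby cycles $\psi=\Psi^{\mathrm{uni}}(M)$ and their monodromy filtration.
\begin{enumerate}[label=(K\arabic*)]
\item The graded pieces $\Gr_a\psi$ are geometrically semisimple.
\item The spectral sequence with first page $\pH{i}f_*\Gr_a\psi$ degenerates on the second page and induces the monodromy filtration on $\pH{i}f_*\psi$.
\end{enumerate}
Zurbuchen \cite[Thm.~5.12]{Zur} proves this when $\cO$ is the strict henselization of a ring essentially of finite type over a field. This leaves out rings such as $\overline{\mathbb F}_p[[t]]$, as well as all rings of mixed characteristic. We settle the equicharacteristic case completely.

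\begin{thmA}
The arithmetic Kashiwara conjecture holds whenever $\cO$ contains a field.
\end{thmA}

An arithmetic sheaf spreads out over a base of finite type over $\mathbb Z[1/\ell]$, and the trait maps to this base. We show that its nearby cycles depend only on the center of the trait and on its orders of contact with a suitable boundary divisor. The trait can therefore be exchanged for other ones, possibly of a different characteristic. This gives the following statement, in which $v$ denotes the valuation of $\cO$.

\begin{thmB}
Let $T$ be integral of finite type over $\mathbb Z[1/\ell]$, let $f\colon X\to Y$ be a proper morphism of $T$-schemes, and let $M$ be a pure family of perverse sheaves (Definition \ref{family}) over the complement $S$ of an ideal $I\neq0$. There are integers $n,C\geq1$ with the following property. Let $\Spec\cO\to T$ map the generic point into $S$. Assume that $n$ is invertible in $\cO$, or that $\cO$ has residue characteristic $p>0$ and $v(p)>C\,v(I)$. Then {\rm(K1)} and {\rm(K2)} hold for $M_K\otimes\rho$, for every Galois representation $\rho$ of $K$.
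\end{thmB}

\subsection*{The monodromy-weight conjecture}
We do not prove the conjecture for all traits of mixed characteristic. Our third theorem determines exactly what is missing for sheaves of geometric origin.

\begin{thmC}
Let $p\neq\ell$ be a prime. In {\rm(a)}, {\rm(b)}, {\rm(d)} and {\rm(e)}, let $K$ range over the finite extensions of $\mathbb Q_p$. The following are equivalent.
\begin{enumerate}[label={\rm(\alph*)}]
\item For every smooth projective $K$-variety $Z$ and every $i$, the representation $H^i(Z_{\overline K},\Ql)$ is monodromy pure of weight $i$.
\item For every geometrically irreducible lisse sheaf $L$ of geometric origin on an open subset of $\PP^1_K$, all but finitely many stalks $L_y$ at closed points are monodromy pure.
\item {\rm(K1)} and {\rm(K2)} hold for all geometrically semisimple perverse sheaves of geometric origin, over all strictly henselian traits of mixed characteristic $(0,p)$.
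\item {\rm(K1)} holds for all geometrically semisimple perverse sheaves of geometric origin on the generic fiber of the cone $\{xy=zw\}\subset\mathbb A^4_{\cO_K}$.
\item On every quasi-projective $\cO_K$-scheme, the nearby cycles of a geometrically irreducible perverse sheaf of geometric origin are monodromy pure.
\end{enumerate}
\end{thmC}

Statement (a) is the monodromy-weight conjecture. Statements (b), (d) and (e) look much weaker, because they are insensitive to tensoring with a constant representation. For instance, (b) says nothing directly about the cohomology of a rigid variety. Statement (d) involves neither weights nor direct images. The equivalence shows that, taken over all sheaves of geometric origin, (K2) is a consequence of (K1).

The main point is the implication (d)$\Rightarrow$(a). Suppose that a class $t$ on $\PP^1$ violates the monodromy-weight conjecture. We apply an explicit polynomial in the two monodromy operators to $t\boxtimes t$. The result is a nonsplit extension in the graded nearby cycles at the vertex of the cone over $\PP^1\times\PP^1$.

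\subsection*{Earlier work}
For the constant sheaf on a smooth proper variety, the monodromy-weight conjecture over all equicharacteristic traits is due to Deligne \cite{De80} and Ito \cite{Ito}. Zock \cite{Zoc} studies a related problem for arithmetic local systems. Comparing traits through a normal crossing boundary goes back to \cite[1.9]{De80}, and a comparison across characteristics by logarithmic lifting appears in \cite{Nak}. Our version for perverse sheaves rests on Orgogozo's theorem on nearby cycles over general bases \cite{Org}, in the form given by Hansen and Scholze \cite{HS}.

In mixed characteristic, (a) is known in dimension at most two \cite{RZ,dJ} and for complete intersections in toric varieties \cite{Sch}. M.~Saito \cite{Sa00} reduced it to the nondegeneracy of certain pairings. Esnault and Kerz \cite{EK} reduced it to the monodromy property in (K2) for the Picard--Lefschetz sheaf on $\PP^1$. The pencil argument in Section \ref{sec5} follows theirs, and the new step is the passage from (K1) to (K2). Statement (e) is the analogue of Gabber's theorem; for constant coefficients it is the local conjecture of \cite[Conj.~4.1.1]{HZ}. The idea of deducing global purity from the local purity of an irreducible transform is Laumon's \cite{Lau}. The transform of Section \ref{sec3} is a variant of the one used by Wen \cite{Wen} for the decomposition theorem.

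\subsection*{Overview}
Section \ref{sec1} collects facts on monodromy pure sheaves. In Section \ref{sec2}, we spread out nearby cycles along a boundary stratum and prove Theorems A and B. In Section \ref{sec3}, we test the purity of nearby cycles on a single stalk of a local system. Section \ref{sec4} contains the argument on the cone. In Section \ref{sec5}, we prove Theorem C.

\medskip
\begin{center}\textbf{Notations and conventions}\end{center}
\begin{itemize}
\item The prime $\ell$ is invertible on all schemes. Schemes over a base are separated and of finite presentation. Coefficients are $\Ql$ unless stated otherwise, and functors are derived.
\item We abbreviate ``universally locally acyclic'' by ULA. Relatively perverse sheaves are those of \cite{HS}.
\item A sheaf on $X_K$ is \emph{arithmetic} if $X_K$ has a model over a finitely generated field $k_0$ such that its geometric isomorphism class has a finite orbit under $\mathrm{Aut}(\overline K/k_0)$.
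\item In characteristic zero, a geometrically semisimple perverse sheaf on $X_K$ is \emph{of geometric origin} if each simple factor over $\overline K$ is a summand of some $\pH{i}g_*\Ql$, where $g\colon Z\to X_{\overline K}$ is proper and $Z$ is smooth and quasi-projective.
\item The functor $\Psi$ of nearby cycles is perverse exact. It commutes with proper pushforward, smooth pullback, duality and external products \cite[\S4]{Ill}. The summand on which inertia acts unipotently is $\Psi^{\mathrm{uni}}$.
\item The monodromy operator is $N\colon\psi(1)\to\psi$, its filtration is $\Fil_a$, and the graded pieces are $\Gr_a$.
\item Weights are real numbers, taken with respect to a fixed isomorphism $\Ql\cong\mathbb C$. Every Weil sheaf over a finite field is mixed \cite{Laf,De12}. The weight filtration is $W$.
\end{itemize}

\section{Monodromy pure sheaves}\label{sec1}
In this section we recall how weights imply (K1) and (K2).

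A perverse sheaf $\psi$ over a finite field, with a nilpotent operator $N$, is \emph{monodromy pure of weight $w$} if $\Gr_a\psi$ is pure of weight $w+a$ for all $a$. Equivalently, its weights lie in $w+\mathbb Z$ and the maps $N^a\colon\Gr^W_{w+a}\psi(a)\to\Gr^W_{w-a}\psi$ are isomorphisms for $a\geq0$.

On a point, $\psi$ is a vector space graded by weights, and it is a sum of graded Jordan blocks for $N$. We call the average weight of a block its \emph{center}. We write $J_m=\bigoplus_{b=0}^m\Ql(-b)$ for the standard block, which has center $m$.

\begin{lemma}\label{linalg}
\begin{enumerate}
\item Monodromy purity of weight $w$ passes to direct summands and extensions.
\item If $\psi,\psi'$ are monodromy pure of weights $w,w'$, then $\psi\boxtimes\psi'$ is monodromy pure of weight $w+w'$. Its monodromy filtration is the tensor product filtration.
\item Let $V$ be a vector space which is monodromy pure of weight $w$. The centers of a subobject of $V$ are $\leq w$. Those of a quotient are $\geq w$.
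\item The centers of a tensor product are the sums of the centers of the factors. If $V$ has a block of length $m+1$ and center $c$, then $c+m$ is a weight of the kernel of $N$ on $V\otimes J_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Point (1) follows from the exactness of $\Gr^W$. Points (2) and (4) follow from the primitive decomposition and the Clebsch--Gordan formula \cite[1.6]{De80}. For (3), a vector in $V$ killed by $N^{m+1}$ has weights $\leq w+m$. Apply this to the top vector of a block of length $m+1$ in the subobject, and dualize for quotients.
\end{proof}

Over a trait with finite residue field, inertia acts quasi-unipotently on nearby cycles. We then regard $\Psi(M)$ as a Weil sheaf with operator $N$, after a finite extension. Monodromy purity does not depend on the extension or on the lift of Frobenius.

\begin{definition}
Let $f\colon X\to Y$ be proper over a trait and let $M$ be perverse on $X_K$.
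\begin{enumerate}
\item We say $(f,M)$ satisfies (K) if (K1) and (K2) hold for $M_{K'}\otimes\rho$, for all finite extensions $K'/K$ and all Galois representations $\rho$ of $K'$.
\item Suppose the residue field is finite. We say $(f,M)$ satisfies (G) if there is a $w$ such that $\Psi(M)$ is monodromy pure of weight $w$ and each $\pH{i}f_*\Psi(M)$ is monodromy pure of weight $w+i$.
\end{enumerate}
\end{definition}

Assertions (K1) and (K2) pass to direct summands and finite sums. Moreover, $\Psi^{\mathrm{uni}}$ over $K$ is a summand of $\Psi^{\mathrm{uni}}$ over any finite extension, with the same $N$ up to a scalar. So (K1), (K2) and (K) may be checked after a finite extension.

\begin{lemma}\label{GK}
Let $f$ be proper over a finite field. Suppose $\psi$ is monodromy pure of weight $w$ and each $\pH{i}f_*\psi$ is monodromy pure of weight $w+i$. Then $\psi\otimes J_m$ satisfies {\rm(K1)} and {\rm(K2)} for all $m$.
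\end{lemma}
\begin{proof}
The hypothesis passes to $\psi\otimes J_m$ by Lemma \ref{linalg}, so we may take $m=0$. Pure perverse sheaves are geometrically semisimple \cite[5.3.8]{BBD}, which gives (K1). The term $\pH{i}f_*\Gr_a\psi$ is pure of weight $w+a+i$. The $r$-th differential maps it to a term of weight $w+a+i+1-r$, so it vanishes for $r\geq2$. The induced filtration is the weight filtration shifted by $w+i$, which is the monodromy filtration by assumption.
\end{proof}

We use Gabber's theorem in the following form. It results from \cite[Thm.~5.1.2]{BB} applied to $M$ and to the pure sheaves $\pH{i}f_*M$.

\begin{theorem}[Gabber]\label{gabber}
Consider the trait at a place of a global function field $K$. If $M$ spreads out to a ULA sheaf over a curve whose closed fibers are pure perverse sheaves of a fixed weight, then $(f,M)$ satisfies {\rm(G)} for every proper $f$.
\end{theorem}

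\section{Spreading out nearby cycles}\label{sec2}
This section proves Theorems A and B. We extend a family of perverse sheaves across the boundary of its base, after extracting all $\ell$-power roots of the boundary equations. The restriction of this extension to a stratum computes the nearby cycles of every trait centered on the stratum.

\subsection{Pure families}
\begin{definition}\label{family}
Let $T$ be integral of finite type over $\mathbb Z[1/\ell]$, let $S\subset T$ be a dense open subset, and let $X$ be a $T$-scheme. A \emph{pure family} over $S$ is a relatively perverse sheaf $M$ on $X_S$ with two properties. Its fibers at closed points of $S$ are pure of a fixed weight. It is of the form $\cM\otimes\Ql$ for a ULA complex $\cM$ with coefficients in the ring of integers of a finite extension of $\mathbb Q_\ell$.
\end{definition}
We write $\lambda$ for a uniformizer of this ring of integers. The second property can always be achieved by shrinking $S$, by generic local acyclicity.

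\begin{lemma}\label{spread}
Let $\cO$, $f$ and $M$ be as in the conjecture. After a finite extension of $K$, we have $M=\bigoplus M_j\otimes\rho_j$ with Galois representations $\rho_j$. Here each $(f,M_j)$ is pulled back from a proper morphism and a pure family along a map $\Spec\cO\to T$ which preserves generic points.
\end{lemma}
\begin{proof}
By \cite[Thms.~1.12, 1.14]{Zur}, there is such a decomposition in which $M_j$ is geometrically irreducible and descends to a finitely generated field $F\subset K$. After further finite extensions, $M_j$ is the intermediate extension of a shifted lisse sheaf $L$ on a smooth geometrically connected $F$-variety with a rational point $s$. We may also twist $L$ so that $\det L_s$ is trivial.

Choose a finitely generated ring $R\subset\cO$ with fraction field $F$ over which $f$ is defined, and put $T=\Spec R$. By \cite[Thms.~2.7, 6.6]{Zur}, the sheaf $L$ extends over a dense open $S\subset T$ with geometrically irreducible fibers. At a closed point of $S$, the determinant has finite geometric monodromy \cite[1.3.4]{De80} and is trivial at $s$. So it has finite order, and the fiber of $L$ is pure of weight zero \cite[Prop.~VII.7]{Laf}, \cite{De12}. After shrinking $S$, the intermediate extensions of the fibers form a ULA family \cite[Lem.~1.15]{Zur}. They are pure by \cite[5.3.2]{BBD}.
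\end{proof}

\subsection{Extension across the boundary}
We use the following facts on ULA complexes \cite[Thms.~1.7, 1.10, \S3]{HS}.
\begin{enumerate}[label=(U\arabic*)]
\item Over an absolutely integrally closed valuation ring, restriction to the generic fiber is an equivalence from ULA complexes to constructible complexes. Its inverse is the direct image. In particular, the special fiber of a ULA complex is the nearby cycle complex of its generic fiber.
\item With finite coefficients, the category of ULA complexes commutes with cofiltered limits of bases along affine maps.
\item If $A$ is ULA with finite coefficients $\Lambda$ and $j$ is a pro-\'etale morphism to the base, then $j_*j^*A=A\otimes j_*\Lambda$.
\item Over a regular connected base, restriction of ULA relatively perverse sheaves to the generic fiber is fully faithful.
\end{enumerate}

Fix a pure family. We call an alteration $T'\to T$ \emph{adapted} if $T'$ is regular, the preimage of $T-S$ is the support of a strict normal crossing divisor $D$, and $\cM/\lambda$ extends Zariski locally on $T'$ to a ULA complex.

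\begin{lemma}\label{adapted}
For every closed subset $B\subsetneq T$, there is an adapted alteration on which the preimage of $B\cup(T-S)$ lies in a strict normal crossing divisor.
\end{lemma}
\begin{proof}
Let $\overline F$ be an algebraic closure of the function field. Let $V$ be a valuation ring of $\overline F$ with center on $T$. By (U1), the geometric generic fiber of $\cM/\lambda$ extends to a ULA complex over $V$. By (U2), this extension is defined on an open subset $T_V$ of some alteration, containing the center of $V$.

Let $S_V^+$ be the normalization in $\overline F$ of the preimage of $S$ in $T_V$. The inclusion $j$ of its generic point satisfies $j_*\Lambda=\Lambda$, because its local rings are strictly henselian. By (U3), a ULA complex over $S_V^+$ is the direct image of its generic fiber. Hence the extension agrees with $\cM/\lambda$ over $S^+_V$. By (U2), it does so after a finite cover of $T_V$.

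The space of these valuation rings is quasi-compact, so finitely many $T_V$ suffice. Choose an alteration dominating the corresponding ones, and blow up the preimage of $T-S$ so that it supports a Cartier divisor. De Jong's theorem \cite[Thms.~4.1, 8.2]{dJ} now gives the result.
\end{proof}

Replace $T$ by an adapted alteration and fix a point $x\in T$. After shrinking $T$ around $x$, the reduction $\cM/\lambda$ extends to a ULA complex $A$ on $X$. We can also assume that $D=V(t_1\cdots t_r)$, where each $V(t_i)$ is a component of $D$ through $x$. Let $Z$ be a dense regular open subset of the closure of $x$.

\begin{proposition}\label{stratum}
There is a ULA relatively perverse sheaf $P$ on $X_Z$, with commuting nilpotent operators $N_i\colon P(1)\to P$ for $1\leq i\leq r$, such that the following holds. Consider a trait mapping to $T$, with center $z\in Z$ and generic point in $T-D$. Put $a_i=v(t_i)$. Then inertia acts quasi-unipotently on $\Psi(M_K)$, and
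\[
(\Psi(M_K),N)\cong\Big(P_{\overline z},\ \sum_i a_iN_i\Big).
\]
If the trait has finite residue field $\kappa(z)$ and $t_i=s^{a_i}$ for a uniformizer $s$, this isomorphism is compatible with a suitable lift of Frobenius.
\end{proposition}
\begin{proof}
Let $T_\infty$ be the limit of the regular schemes $T[t_1^{1/\ell^e},\dots,t_r^{1/\ell^e}]$. Let $j$ be the inclusion of the complement of $D$ in $T_\infty$. By absolute purity \cite{Fuj}, the higher direct images of $\mathbb F_\ell$ at each finite level are exterior powers of the Kummer classes of the boundary equations. The transition maps kill these classes, so $j_*\mathbb F_\ell=\mathbb F_\ell$. By (U3), we obtain $j_*(\cM/\lambda)=A$ over $T_\infty$.

Each $j_*(\cM/\lambda^e)$ is an iterated extension of copies of $A$, so it is constructible and ULA. These complexes form an adic system. They define a ULA extension $\widetilde M$ of $M$ over $T_\infty$, which is equivariant for $\Gamma=\mathbb Z_\ell(1)^r$. The $t_i$ vanish on $Z$, so $Z$ lifts canonically to $T_\infty$ and is fixed by $\Gamma$. Let $P$ be the restriction of $\widetilde M$ to $X_Z$, with its $\Gamma$-action.

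Given a trait as in the statement, its normalization in $\overline K$ lifts to $T_\infty$. By (U1), we have $\Psi(M_K)=P_{\overline z}$. An element $\sigma$ of inertia acts through $(a_it_\ell(\sigma))_i\in\Gamma$, where $t_\ell$ is the $\ell$-adic tame character. Every point of $Z$ is the center of such a trait, so $P$ is relatively perverse. If $t_i=s^{a_i}$, we define the lift to $T_\infty$ by a system of $\ell$-power roots of $s$, and we take a lift of Frobenius which fixes these roots.

It remains to define the $N_i$. The endomorphism algebra of $P_{\overline x}$ is finite dimensional, and the Galois group of $\kappa(x)$ acts on $\Gamma$ through the cyclotomic character. This character has infinite image because $\kappa(x)$ is finitely generated. The eigenvalues of an element of $\Gamma$ therefore form a finite set stable under a power map of infinite order, so they are roots of unity. The logarithm of the action gives Galois equivariant operators $N_i$ on $P_x$. By (U4), they extend over $Z$. The identity expressing an open subgroup of $\Gamma$ as their exponential holds generically, hence on every fiber.
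\end{proof}

\subsection{Changing the trait}
We keep the notation above. Let $z\in Z$ be a closed point and let $a=(a_1,\dots,a_r)$ be positive integers, with $r\geq1$. A \emph{test trait} for $(z,a)$ is the trait at a finite place of a global field, mapping to $T$ with center $z$ and residue field $\kappa(z)$, such that $t_i=s^{a_i}$ for a uniformizer $s$.

\begin{lemma}\label{test}
Let $T_1\subset T$ be a locally closed subscheme containing $z$. Suppose $\cO_{T_1,z}$ is regular and $t_1,\dots,t_r$ are part of a regular system of parameters. Then there is a test trait for $(z,a)$ which factors through $T_1$.
\end{lemma}
\begin{proof}
Let $u_1,\dots,u_m$ be the remaining parameters. Localize
\[
\cO_{T_1,z}[s]/(t_1-s^{a_1},\dots,t_r-s^{a_r},u_1,\dots,u_m)
\]
at $s=0$. The result has dimension at least one and its maximal ideal is $(s)$. So it is a discrete valuation ring, essentially of finite type over $\mathbb Z$, with finite residue field. It is therefore the local ring of a global field.
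\end{proof}

\begin{proposition}\label{transfer}
Consider a strictly henselian trait mapping to $T$, with center $x$ and generic point in $T-D$. Put $a_i=v(t_i)$. Suppose $r=0$, or suppose that each closed point $z\in Z$ has a test trait for $(z,a)$ over which $(f,M)$ satisfies {\rm(G)}. Then $(f,M_K)$ satisfies {\rm(K)}.
\end{proposition}
\begin{proof}
After a finite extension, inertia acts unipotently on $\Psi(M_K)$. For any representation $\rho$, the sheaf $\Psi^{\mathrm{uni}}(M_K\otimes\rho)$ is then a direct sum of sheaves $P_{\overline x}\otimes J_m$, where $P$ carries the operator $\sum a_iN_i$ up to a scalar. So it suffices to prove (K1) and (K2) for the generic fiber of $P\otimes J_m$.

By Proposition \ref{stratum}, each closed fiber $P_z$ satisfies the hypothesis of Lemma \ref{GK}. If $r=0$, this holds because $P_z=M_z$ is pure. Hence (K1) and (K2) hold for $P_z\otimes J_m$.

Form the monodromy filtrations and the spectral sequence in the abelian categories of relatively perverse sheaves on $X_Z$ and $Y_Z$. Restriction to a fiber is exact, so these constructions commute with it. Assertion (K2) is the vanishing of finitely many constructible objects: the images of the higher differentials, and the quotients of the sum of the two filtrations by their intersection. They vanish on all closed fibers, so they vanish. Finally, a constructible complex which is geometrically semisimple on a dense set of fibers is so on the generic fiber \cite[Prop.~4.4]{Zur}. This gives (K1).
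\end{proof}

\begin{proof}[Proof (Thm.~B)]
We prove (K). A trait lifts to any alteration after a finite extension, and this does not change ratios of valuations. By Theorem \ref{gabber} and Proposition \ref{transfer}, it suffices to find test traits of positive characteristic on an adapted alteration.

If $T$ has positive characteristic, take any adapted alteration and apply Lemma \ref{test} with $T_1$ equal to it. Assume now that $T$ is flat over $\mathbb Z$.

Choose an adapted alteration $T'$. Choose $n$ such that $T'$ and all intersections of components of $D$ are smooth over $\mathbb Z[1/n]$. If $n$ is invertible in $\cO$, we may assume it is invertible on $Z$. We then apply Lemma \ref{test} with $T_1$ the fiber of $T'\to\Spec\mathbb Z$ through $z$.

For the remaining traits, choose an adapted alteration $T''$ on which $D\cup V(n)$ lies in a strict normal crossing divisor. Let $C\geq1$ bound the order of vanishing of $n$ along the components of $D$. Let $p\mid n$ be the residue characteristic of $\cO$ and let $x\in T''$ be its center. If every component of $V(p)$ through $x$ lies in $D$, then
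\[
v(p)\leq C\sum_i v(t_i)\leq C\,v(I),
\]
because $I$ is locally contained in $(t_1\cdots t_r)$. So if $v(p)>C\,v(I)$, some component $T_1$ of $V(p)$ through $x$ is not contained in $D$. It contains $Z$, has characteristic $p$, and satisfies the hypothesis of Lemma \ref{test}.
\end{proof}

\begin{proof}[Proof (Thm.~A)]
By Lemma \ref{spread}, it suffices to treat $M_K\otimes\rho$ for a pure family $M$. If $\cO$ contains $\mathbb Q$, then $n$ is invertible in $\cO$. If $\cO$ contains $\mathbb F_p$, then $v(p)=\infty$, while $v(I)$ is finite. In both cases Theorem B applies.
\end{proof}

\section{Testing purity on a stalk}\label{sec3}
From now on $K$ is a finite extension of $\mathbb Q_p$ with residue field $k$. We reduce the purity of nearby cycles on $\PP^n_{\cO_K}$ to that of a single Galois representation.

Fix $m>1$ prime to $p$ and assume $\mu_m\subset K$. Let $\chi$ be a nontrivial Kummer sheaf on $\mathbb G_m$ of order $m$. Let $\mathcal K$ be the extension by zero of $\chi[1]$ to $\PP^1$. It is ULA over $\cO_K$ and has no cohomology on the geometric fibers. For $d\geq1$, embed $\PP^n\times\PP^1$ in $\PP^e$ by $\cO(d,1)$. A point of the dual space $\check\PP$ is a pair $(u,v)$ of forms of degree $d$, up to a common scalar. Let $p_1,p_2$ be the projections from the incidence variety in $\PP^e\times\check\PP$. Over $K$ or $k$, we put
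\[
\Phi_d(G)=p_{2*}p_1^*(G\boxtimes\mathcal K)[e-1].
\]
This functor commutes with $\Psi$. It raises the weight of a pure complex by $e$. Since $\mathcal K$ has no cohomology, proper base change gives
\begin{equation}\label{stalk}
\Phi_d(G)_{(u,v)}=R\Gamma_c\big(\{uv\neq0\},\,G\otimes\chi(-u/v)\big)[e].
\end{equation}

\begin{lemma}\label{radon}
Let $G\neq0$ be a perverse sheaf on $\PP^n$ over $\overline K$ or $\overline k$.
\begin{enumerate}
\item The complex $\Phi_d(G)$ is perverse. It is simple if $G$ is simple.
\item For all sufficiently divisible $d$, the generic stalk of $\Phi_d(G)$ is nonzero.
\end{enumerate}
\end{lemma}
\begin{proof}
The sheaf $G\boxtimes\mathcal K$ has no cohomology. So $\Phi_d(G)$ is the compactly supported direct image of its pullback to the complement of the incidence variety, shifted by $e$. This complement is affine over $\check\PP$. Artin vanishing and duality show that $\Phi_d(G)$ is perverse.

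The Radon transform is an equivalence on perverse sheaves modulo constant ones \cite{Bry}, \cite[Ch.~IV]{KW}. Since $p_1$ is a projective bundle, $\Phi_d(G)$ has no cohomology. Thus it has no constant subobject or quotient. This proves (1).

For (2), we first find a form $h$ of positive degree with $H^0_c(\{h\neq0\},G)\neq0$, by induction on $n$. If $G$ has finite support, take $h$ invertible on the support. Otherwise, a general hyperplane $H=V(l)$ has the property that $G|_H[-1]$ is perverse and nonzero. Choose a form for this sheaf by induction, and extend it to a form $h'$ on $\PP^n$. The open set $U=\{h'\neq0\}$ is affine, so $H^{-1}_c(U,G)=0$. Hence $H^{-1}_c(U\cap H,G)$ injects into $H^0_c(U-H,G)$, and $h=h'l$ works.

By \eqref{stalk}, if $d=b\deg h$ then $\mathcal H^{-e}\Phi_d(G)$ is nonzero at $(h^b,h^b)$. For a perverse sheaf on a smooth variety of dimension $e$, the sheaf $\mathcal H^{-e}$ has no sections supported on a proper closed subset. So its generic stalk is nonzero.
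\end{proof}

\begin{proposition}\label{testpurity}
Let $G$ be perverse on $\PP^n_K$, let $d$ be sufficiently divisible, and put $L=\mathcal H^{-e}\Phi_d(G)$. There is a dense open subset $U\subset\check\PP_k$ with the following property. If $L_y$ is monodromy pure of weight $w$ for one closed point $y\in\check\PP_K$ specializing into $U$, then $\Psi(G)$ is monodromy pure of weight $w$.
\end{proposition}
\begin{proof}
Put $\psi=\Psi(G)$. By Lemma \ref{radon}, we may choose $d$ so that $\Phi_d(A)$ has nonzero generic stalk for each simple subquotient $A$ of $\psi$. Choose $U$ such that all these $\Phi_d(A)$ are lisse on $U$. We also require that $U$ avoids the closure of the locus where $\Phi_d(G)$ is not lisse.

Let $z\in U$ be the specialization of $y$. On subquotients of $\psi$, the functor $A\mapsto\mathcal H^{-e}\Phi_d(A)_z$ is exact and faithful, and it preserves weights. It therefore suffices to show that its value $V$ on $\psi$ is monodromy pure of weight $w$.

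Since $\Phi_d$ commutes with $\Psi$, the space $V$ consists of the sections of $L$ on the geometric Milnor fiber of $\check\PP_{\cO_K}$ at $z$. This Milnor fiber is connected, and $L$ is lisse on it. So $V$ embeds in $L_y$, equivariantly for an open subgroup of the Galois group. The same argument for the Verdier dual of $\Phi_d(G)$ embeds $V^\vee$ in $L_y^\vee$. By Lemma \ref{linalg}(3), all centers of $V$ equal $w$.
\end{proof}

\section{The cone}\label{sec4}
In this section we deduce a global statement on $\PP^1$ from (K1) on the cone.

Let $Q=\PP^1\times\PP^1$ and let $\mathcal C=\{xy=zw\}$ be its affine cone. Let $\pi\colon\widetilde{\mathcal C}\to\mathcal C$ be the blow-up of the vertex, and let $q\colon\widetilde{\mathcal C}\to Q$ be the projection, which is a line bundle. We write $i$ for the inclusion of the vertex and $j$ for that of its complement. For a perverse sheaf $G$ on $Q$ over a field, put
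\[
\Theta(G)=\pi_*q^*G[1],\qquad G^\circ=j^*\Theta(G).
\]
The functor $\Theta$ commutes with $\Psi$. We have $i^*\Theta(G)=R\Gamma(Q,G)[1]$ and $i^!\Theta(G)=R\Gamma(Q,G)(-1)[-1]$, where cohomology is taken over the algebraic closure. So if $R\Gamma(Q,G)$ is concentrated in degree zero, then
\begin{equation}\label{small}
\Theta(G)=j_{!*}G^\circ.
\end{equation}

\begin{theorem}\label{cone}
Let $M$ be perverse on $\PP^1_K$ with $H^{\pm1}(\PP^1_{\overline K},M)=0$. Suppose that inertia acts unipotently on $\psi=\Psi(M)$ and that $\psi$ is monodromy pure of weight $w$. If $\Gr_0\Psi(\Theta(M\boxtimes M))$ is geometrically semisimple, then the kernel of $N$ on $H=H^0(\PP^1_{\overline K},M)$ has weights $\leq w$.
\end{theorem}

We sketch the argument. Semisimplicity at the vertex forces certain classes which vanish in the cohomology of $\psi\boxtimes\psi$ to vanish in that of its graded piece $\Gr_0$. An invariant class of too large a weight in $H$ produces a class for which this fails.

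After a twist we assume $w=0$. We work over $\overline k$ and put
\[
F=\psi\boxtimes\psi,\qquad F_0=\ker(N\colon F\to F(-1))\subset\Fil_0F .
\]
Let $\eta$ be the hyperplane class of $Q$.

\begin{lemma}\label{vanish}
Let $\xi\in H^0(Q,F_0)$ satisfy $\eta\cup\xi=0$. If $\xi$ maps to zero in $H^0(Q,F)$, then it maps to zero in $H^0(Q,\Gr_0F)$.
\end{lemma}
\begin{proof}
For $G$ perverse on $Q$, write ${}^pj_*$ for $\pH{0}j_*$. The quotient ${}^pj_*G^\circ/j_{!*}G^\circ$ is the vector space $h(G)=H^0(i^*j_*G^\circ)$ placed at the vertex. The Gysin sequence of the zero section of $q$ gives an exact sequence, functorial in $G$,
\[
H^1(Q,G)\to h(G)\to H^0(Q,G)(-1)\xrightarrow{\ \pm\eta\ }H^2(Q,G).
\]
Hence $\xi$ lifts to a class $\widetilde\xi\in h(F_0)$. By the K\"unneth formula, $R\Gamma(Q,F)=H\otimes H$ lies in degree zero. In particular $H^1(Q,F)=0$, and so $\widetilde\xi$ maps to zero in $h(F)$.

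Put $P=\Psi(\Theta(M\boxtimes M))$. By \eqref{small}, we have $P=\Theta(F)=j_{!*}F^\circ$. Let $E\subset{}^pj_*F_0^\circ$ be the preimage of the span of $\widetilde\xi$. The functor ${}^pj_*$ is left exact, so $E$ is a subobject of ${}^pj_*F^\circ$ killed by $N$. It lies in $P$, because $\widetilde\xi$ vanishes in $h(F)$. Thus $E\subset\Fil_0P$.

We have $j^*\Gr_0P=(\Gr_0F)^\circ$. The two composites
\[
E\to\Gr_0P\to{}^pj_*(\Gr_0F)^\circ
\qquad\text{and}\qquad
E\to{}^pj_*F_0^\circ\to{}^pj_*(\Gr_0F)^\circ
\]
agree away from the vertex, so they agree by adjunction. Since $\Gr_0P$ is semisimple, the first one lands in $j_{!*}(\Gr_0F)^\circ$. Therefore $\widetilde\xi$ maps to zero in $h(\Gr_0F)$, and $\xi$ maps to zero in $H^0(Q,\Gr_0F)$.
\end{proof}

\begin{lemma}\label{lift}
Let $t\in H$ be a nonzero vector of weight $a\geq0$ with $N^{a+1}t=0$. Put $\psi_a=\ker N^{a+1}\subset\Fil_a\psi$. Then $t$ lifts to a class $\widetilde t\in H^0(\PP^1,\psi_a)$ whose image $\overline t$ in $H^0(\PP^1,\Gr_a\psi)$ is nonzero.
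\end{lemma}
\begin{proof}
Let $B\cong\psi/\psi_a$ be the image of $N^{a+1}\colon\psi\to\psi(-a-1)$, and let $B'$ be the cokernel. The subobject $B$ contains $\Fil_{-a-1}\psi(-a-1)$, so $B'$ has weights $\geq a+2$. Hence $H^{-1}(\PP^1,B')$ has weights $\geq a+1$.

The image of $t$ in $H^0(\PP^1,B)$ maps to $N^{a+1}t=0$, so it comes from $H^{-1}(\PP^1,B')$. It has weight $a$, so it vanishes. This gives $\widetilde t$. If $\overline t$ were zero, then $t$ would come from $H^0(\PP^1,\Fil_{a-1}\psi)$, which has weights $\leq a-1$.
\end{proof}

\begin{proof}[Proof (Thm.~\ref{cone})]
The weights of $H$ are integers. Suppose $t\neq0$ has weight $a\geq1$ and $Nt=0$. We use the classes of Lemma \ref{lift} and suppress Tate twists. Consider the morphism
\[
\Omega=\sum_{b=0}^a(-1)^b\,N^b\boxtimes N^{a-b}\colon\ \psi_a\boxtimes\psi_a\to F.
\]
The sum telescopes after composition with the monodromy operator of $F$:
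\[
(N\boxtimes1+1\boxtimes N)\,\Omega=1\boxtimes N^{a+1}+(-1)^aN^{a+1}\boxtimes1=0 .
\]
So $\Omega$ lands in $F_0$. Put $\xi=\Omega(\widetilde t\boxtimes\widetilde t)\in H^0(Q,F_0)$.

The class $\eta$ is the sum of the hyperplane classes of the two factors. Each of them kills $\widetilde t$, because $H^2(\PP^1,\psi_a)=0$ for the perverse sheaf $\psi_a$. Hence $\eta\cup\xi=0$. The image of $\xi$ in $H^0(Q,F)=H\otimes H$ is $\sum(-1)^bN^bt\otimes N^{a-b}t$. This is zero because $Nt=0$ and $a\geq1$.

On the other hand, $\Gr_0F=\bigoplus_c\Gr_c\psi\boxtimes\Gr_{-c}\psi$ by Lemma \ref{linalg}(2). The $b$-th term of $\Omega$ contributes only to the summand $c=a-2b$. So the component of $\xi$ in the cohomology of the summand $c=a$ is $\overline t\boxtimes N^a\overline t$. It is nonzero, since $N^a\colon\Gr_a\psi\to\Gr_{-a}\psi$ is an isomorphism. This contradicts Lemma \ref{vanish}.
\end{proof}

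We regard $J_m$ as a Galois representation of $K$ with unipotent inertia.

\begin{corollary}\label{centers}
If the hypotheses of Theorem \ref{cone} hold for $M\otimes J_m$, with weight $w+m$, for all $m\geq0$, then all centers of $H$ are $\leq w$.
\end{corollary}
\begin{proof}
Suppose $H$ has a block of length $m+1$ and center $c$. By Lemma \ref{linalg}(4), the kernel of $N$ on $H\otimes J_m$ has the weight $c+m$. Theorem \ref{cone} gives $c+m\leq w+m$.
\end{proof}

\section{The monodromy-weight conjecture}\label{sec5}
We prove Theorem C by establishing
\[
\text{(a)}\Rightarrow\text{(b)}\Rightarrow\text{(e)}\Rightarrow\text{(d)}\Rightarrow\text{(a)}
\qquad\text{and}\qquad
\text{(a)}\Rightarrow\text{(c)}\Rightarrow\text{(d)}.
\]
The implication (c)$\Rightarrow$(d) is the passage to the strict henselization of $\cO_K$. We freely take finite extensions of $K$. We also use the decomposition theorem and the relative hard Lefschetz theorem in characteristic zero \cite[6.2]{BBD}.

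\subsection{From varieties to sheaves}
\begin{proof}[Proof of {\rm(a)$\Rightarrow$(b)}]
On a dense open subset, $L$ is geometrically a summand of $R^ig_*\Ql$ for a smooth projective morphism $g$. The corresponding isotypic component is $L\otimes V$ for a nonzero Galois representation $V$, and it is a summand over $K$. So $L_y\otimes V$ is monodromy pure by (a). By Lemma \ref{linalg}(4), all centers of $L_y$ are equal.
\end{proof}

\begin{proof}[Proof of {\rm(b)$\Rightarrow$(e)}]
Taking the intermediate extension, we may assume that the sheaf $G$ lives on $\PP^n_K$. It is still of geometric origin, as one sees by compactifying the smooth variety $Z$ in the definition. The sheaf $\mathcal K$ is a summand of the direct image of $\Ql[1]$ under the $m$-th power map of $\PP^1$. Hence $\Phi_d(G)$ is of geometric origin.

For sufficiently divisible $d$, Lemma \ref{radon} shows that $L=\mathcal H^{-e}\Phi_d(G)$ is a geometrically irreducible lisse sheaf on a dense open subset. Its restriction to a general line is of geometric origin, and it is geometrically irreducible by Zariski's theorem on fundamental groups. We choose such a line whose reduction meets the open set $U$ of Proposition \ref{testpurity}. Infinitely many of its closed points specialize into $U$. By (b), the stalk $L_y$ is monodromy pure at one of them, and Proposition \ref{testpurity} applies.
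\end{proof}

\begin{proof}[Proof of {\rm(e)$\Rightarrow$(d)}]
By \cite[Thm.~1.14]{Zur}, it suffices to treat $G\otimes\rho$ with $G$ geometrically irreducible. After a finite extension, its unipotent nearby cycles are a direct sum of sheaves $\Psi(G)\otimes J_m$. These are monodromy pure, so their graded pieces are geometrically semisimple.
\end{proof}

\begin{lemma}\label{mixedgabber}
Assume {\rm(a)}. Let $f\colon X\to Y$ be proper over $\cO_K$. Let $g\colon Z\to X_K$ be proper, with $Z$ smooth and quasi-projective. Then $(f,\pH{i}g_*\Ql)$ satisfies {\rm(G)}.
\end{lemma}
\begin{proof}
We show that $\Psi(\pH{i}g_*\Ql)$ is monodromy pure of weight $i$. This is local on $X$. After embedding $X$ and compactifying $Z$, we may assume $X=\PP^n$ and $Z$ is smooth projective.

Since $\Phi_d$ is perverse exact, the sheaf $L$ of Proposition \ref{testpurity} has stalk $H^i_c(\{uv\neq0\}\subset Z_{\overline K},\chi(-u/v))$ at a general point $(u,v)$. This is a direct summand of $H^i$ of the variety
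\[
\{u\mu_0^m+v\mu_1^m=0\}\subset Z\times\PP^1,
\]
which is smooth and projective by Bertini's theorem. So the stalk is monodromy pure of weight $i$ by (a). The points specializing into $U$ are Zariski dense, and Proposition \ref{testpurity} gives the claim.

By relative hard Lefschetz and \cite{De68}, the complex $g_*\Ql$ is the sum of its shifted perverse cohomology sheaves over $K$. So $\pH{j}f_*\pH{i}g_*\Ql$ is a summand of $\pH{i+j}(fg)_*\Ql$. Its nearby cycles are monodromy pure of weight $i+j$, by the first part applied to $fg$.
\end{proof}

\begin{proof}[Proof of {\rm(a)$\Rightarrow$(c)}]
In this proof, $K$ is the fraction field of the given trait. By \cite[Thm.~1.14]{Zur}, it suffices to treat $G\otimes\rho$, where $G$ is geometrically irreducible and geometrically a summand of $M=\pH{i}g_*\Ql$. Then $G\otimes V$ is a summand of $M$ for some $V\neq0$. Hence $G\otimes\rho$ is a summand of $M\otimes V^\vee\otimes\rho$, and it suffices to prove (K) for $(f,M)$.

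Spread out $f$ over a finitely generated subring of $\cO$, with spectrum $T$. Spread out $g$ over a dense open $S\subset T$, such that $Z$ is smooth and quasi-projective over $S$. After shrinking $S$, the relative perverse cohomology sheaf $\pH{i}g_*\Ql$ is a pure family. Pass to an adapted alteration.

Lemma \ref{test}, with $T_1=T$, provides test traits at all closed points of the stratum. Their residue characteristic is $p$. If such a trait belongs to a function field, (G) holds by Theorem \ref{gabber}. If it belongs to a number field, (G) holds by Lemma \ref{mixedgabber} applied to its completion. Proposition \ref{transfer} now gives (K).
\end{proof}

\begin{remark}
The variety used in Lemma \ref{mixedgabber} has the same dimension as $Z$. Since (a) is known in dimension at most two, (c) holds unconditionally for the summands of $\pH{i}g_*\Ql$ with $\dim Z\leq2$.
\end{remark}

\subsection{From the cone to varieties}
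\begin{proof}[Proof of {\rm(d)$\Rightarrow$(a)}]
We argue by induction on $n=\dim Z$, the case $n=0$ being trivial. By \cite[Thm.~6.5]{dJ} and Lemma \ref{linalg}(1), we may assume that $Z$ is the generic fiber of a projective strictly semistable scheme.

Choose a pencil of hyperplane sections whose axis and general member are transversal to all closed strata of the special fiber. Blowing up the axis gives a strictly semistable scheme $\widetilde{\mathcal Z}$ with a morphism $\varphi$ to $\PP^1_{\cO_K}$. The cohomology of $Z$ is a summand of that of the generic fiber $\widetilde Z$. Put $M^i=\pH{i}\varphi_*\Ql[n]$ on $\PP^1_K$. By weak Lefschetz and duality, $M^i$ is geometrically constant for $i\neq0$. The same holds for the pencil induced on each closed stratum.

We claim that $\Psi(M^0)$ is monodromy pure of weight $n$. Let $\psi'=\Psi(\Ql[n])$ on $\widetilde{\mathcal Z}$. By \cite{RZ} and \cite[\S2]{Sa03}, inertia acts unipotently on $\psi'$, and $\psi'$ is monodromy pure of weight $n$. Its graded pieces are sums of twisted constant perverse sheaves on the closed strata. So in the weight spectral sequence for $\varphi_*\psi'$, all terms outside perverse degree zero are geometrically constant. Modulo geometrically constant sheaves, we therefore have
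\[
\Gr^W_b\Psi(M^0)\cong\pH{0}\varphi_*\Gr^W_b\psi'
\]
for all $b$. It follows that
\[
N^a\colon\Gr^W_{n+a}\Psi(M^0)(a)\to\Gr^W_{n-a}\Psi(M^0)
\]
has geometrically constant kernel and cokernel.

Let $z$ be a general closed point of $\PP^1_k$ and let $y$ be a lift. Near $\varphi^{-1}(z)$, the scheme $\widetilde{\mathcal Z}$ is \'etale locally the product of the fiber over $y$ with the base of the pencil. So the stalk of $\Psi(M^0)$ at $z$ is $H^{n-1}(\widetilde Z_{\overline y},\Ql)[1]$. This is monodromy pure by induction. Hence the kernel and cokernel above vanish at $z$, and being constant they vanish. This proves the claim.

The sheaf $M^0$ is geometrically semisimple. Write $M^0=M^c\oplus M$, where $M^c$ is its geometrically constant part. Then $H^{\pm1}(\PP^1_{\overline K},M)=0$, the sheaf $M$ is self-dual up to the twist by $n$, and $\Psi(M)$ is monodromy pure of weight $n$.

For each $m$, the sheaf $\Theta((M\otimes J_m)\boxtimes(M\otimes J_m))$ is perverse and geometrically semisimple by \eqref{small}. It is of geometric origin: its simple factors occur in the direct image of the constant sheaf on the line bundle $\widetilde{\mathcal C}\times_Q(\widetilde Z\times\widetilde Z)$. Inertia acts unipotently on its nearby cycles. So (d) and Corollary \ref{centers} show that all centers of $H^0(\PP^1_{\overline K},M)$ are $\leq n$. By Poincar\'e duality they all equal $n$.

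The remaining sheaves $M^c$ and $M^i$ for $i\neq0$ are of the form $V[1]$, where $V$ is a summand of the cohomology of a smooth fiber of $\varphi$. By induction $V$ is monodromy pure of the corresponding weight, and so are the groups $H^{-1}=V$ and $H^1=V(-1)$. The perverse Leray spectral sequence of $\varphi$ degenerates. Hence $H^j(\widetilde Z_{\overline K},\Ql)$ is an iterated extension of monodromy pure representations of weight $j$. Lemma \ref{linalg}(1) completes the proof.
\end{proof}

\end{document}
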